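\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\ODer}{ODer}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{Odd characteristic classes of closed surface bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we construct characteristic classes of closed surface bundles which come from a Lie algebra of derivations and are not polynomials in the Morita-Miller-Mumford classes. For every genus $g\geq4$, we show that the characteristic map of Matsuyuki and Terashima is non-zero in every odd degree $d$ with $(4g-7)/3<d\leq 2g-3$. In particular, the rational cohomology of the mapping class group is non-zero in all these degrees.
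\end{abstract}

\section{Introduction}

Our aim is to obtain unstable cohomology classes of the mapping class group $\mathcal M_g$ of a closed oriented surface $\Sigma_g$ from derivations. Let $H=H_1(\Sigma_g;\R)$, let $\omega$ be the intersection form, and let $\dd=\ODer^+(\hat LH/(\omega))$ be the Lie algebra of positive outer derivations of the completed free Lie algebra on $H$ modulo $\omega$. Matsuyuki and Terashima \cite{MT} constructed a characteristic map
\[\Phi:H^*(\dd)^{\Sp(H)}\to H^*(\mathcal M_g;\R)\]
and proved that its image contains the Morita-Miller-Mumford classes. They use only the degree one part of $\dd$, which gives nothing more by Kawazumi and Morita \cite{KM}. In the stable range, the rest of $\dd$ gives nothing more either \cite{MW}. So a new class must come from a cocycle which is special to the given genus, and one needs a bundle which detects it.

We prove that, \emph{for every $g\geq4$ and every integer $k$ with}
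\begin{equation}\label{range}
\tfrac23(g-1)<k\leq g-1,
\end{equation}
\emph{the image of $\Phi$ contains a non-zero class of degree $2k-1$} (Theorem \ref{main}). The bound on the genus is sharp, because $\mathcal M_2$ and $\mathcal M_3$ have no odd rational cohomology.

The idea is to prove one relation among the Morita-Miller-Mumford classes in two ways. To each of the polynomials
\[f_1=32x^6-48x^4+18x^2-1,\qquad f_2=6xy-2x^3-2y^3-1\]
we attach a sum of trivalent graphs, which vanishes as a cochain of $\dd$ in the range \eqref{range}. The two polynomials have the same Gaussian expansions at their critical points. Hence a combination of the two sums is formally a coboundary, and its primitive is a cocycle. We evaluate this cocycle in closed form on a fiberwise connected sum of two surface bundles.

The explicit construction of unstable classes is Problem 6.9 of Morita \cite{Mo1}. The groups $H^5(\mathcal M_4)$, $H^5(\mathcal M_5)$ and $H^7(\mathcal M_5)$ were found by Tommasi \cite{To} and by Bergstr\"om and Wennink \cite{BW}, and they are the first three cases of \eqref{range}. The infinite families in \cite{CGP,PW,CLPW} have weight close to the top weight, so their degrees are at least $3g$ minus a constant. The non-tautological algebraic classes of \cite{ACC} have degree at least $2g-2$. To our knowledge, no infinite family of non-tautological classes of $\mathcal M_g$ was known in degrees below $2g-2$, and no non-tautological class was known to lie in the image of $\Phi$.

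Several ingredients are borrowed. The calculus of trivalent graphs goes back to \cite{KM,GN}, and Morita \cite{Mo2} obtained relations from its degeneration in a fixed genus. Our sums over critical points follow topological Landau-Ginzburg models \cite{Va}. The relation attached to $f_1$ is modeled on the $6$-spin relation of Pandharipande, Pixton and Zvonkine \cite{PPZ}, although we do not use their theorem. Lemma \ref{frob} imitates the normalization of the conformal tractor connection \cite{BEG}.

Section 2 collects the tools on derivations, graphs and Gaussian expansions. The cocycles are constructed in Section 3. In Subsections 4.1 and 4.2, we express their values on connected sums by a division formula. In Subsections 4.3 and 4.4, we compute these values and prove the theorem.

\section{Preliminaries}

We fix $g\geq4$ and $k$ satisfying \eqref{range}, and we set
\[m=k-1,\qquad h=g-m,\qquad \epsilon=(-1)^h.\]
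Then $m\geq2$, $h\geq2$ and $m>2h-5$. We use complex coefficients, since we can take real and imaginary parts at the end.

\subsection{Derivations}
Write $\dd=\prod_{j\geq1}\dd_j$, and let $C^*(\dd)$ be the algebra of continuous Chevalley-Eilenberg cochains. For an oriented $\Sigma_g$-bundle $\pi:E\to B$, the construction of \cite[Sections 3 and 4]{MT} gives a flat connection $\eta=\eta_1+\eta_2+\cdots$ with values in the flat bundle with fiber $\dd$. The class $\Phi(\Omega)$ of an invariant cocycle $\Omega$ is represented on $B$ by the form $\Omega(\eta)$. We use two known facts.

\begin{enumerate}
\item[(F1)] The module $\dd_1=\Lambda^3H/H$ is isomorphic to the space of traceless alternating trilinear forms on $H$. The irreducible $\Sp(H)$-module $[2^2]$ occurs exactly once in $\Lambda^2\dd_1$, and the bracket $\Lambda^2\dd_1\to\dd_2$ is non-zero on it \cite{Ha}.
\item[(F2)] Suppose that $u\in H^1(E;H)$ restricts to the identity on each fiber. Then the traceless part of $\pi_!(u^3)\in H^1(B;\Lambda^3H)$ is a universal non-zero multiple of $[\eta_1]$. Indeed, both are non-zero multiples of Morita's extended Johnson class, by \cite{KM} and \cite[Section 4]{MT}.
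\end{enumerate}
We scale the isomorphism in (F1) so that the multiple in (F2) is $1$.

\subsection{Graphs and a Frobenius algebra}
By a tensor category we mean a graded $\C$-linear symmetric monoidal category which is closed under direct sums, direct summands and even shifts of degree. A {\bf scalar} is an endomorphism of the unit object. We write identities between morphisms with variables, as in ordinary tensor calculus.

Let $\mathsf G$ be the tensor category freely generated by an object $H$ of dimension $d=-2g$ with a non-degenerate symmetric bilinear form $\la\,,\ra$ and a symmetric trilinear form $\mu$, both of degree $-2$. Its morphisms are linear combinations of trivalent graphs with legs. A closed graph with $2k$ vertices is a scalar of degree $2k$.

Let $K$ be a non-negatively graded commutative algebra. If we place the symplectic vector space $H$ in degree one, then its dimension is $-2g$, and alternating forms are symmetric in the graded sense. So every element $\mu\in K^1\otimes\Lambda^3H^*$ defines a functor from $\mathsf G$ to graded $K$-modules. We call such a functor a {\bf realization}.

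Put $V=\C1\oplus H\oplus\C o$, where $1$ and $o$ are null vectors of degrees $0$ and $2$, orthogonal to $H$, with $\la1,o\ra=1$. Below, $x,y,z,w$ are variables in $H$. We extend $\mu$ to a symmetric form on $V$ by
\[\mu(1,a,b)=\la a,b\ra,\quad \mu(x,y,o)=\mu_2(x,y),\quad \mu(x,o,o)=\mu_3(x),\quad\mu(o,o,o)=\mu_4,\]
where $\mu_2,\mu_3,\mu_4$ are still to be chosen. The rule $\la ab,c\ra=\mu(a,b,c)$ defines a commutative product with unit $1$. It is associative if and only if the algebraic curvature tensor
\[R(a,b,u,v)=\la au,bv\ra-\la av,bu\ra\]
vanishes. This tensor is zero when an argument is $1$. Its remaining components are
\[W(x,y,z,w)=R(x,y,z,w),\quad Y(x,y,z)=R(x,y,z,o),\quad X(x,y)=R(x,o,y,o).\]

\begin{lem}\label{frob}
{\it In any tensor category containing such $H$ and $\mu$, there is a unique choice of $\mu_2,\mu_3,\mu_4$ for which $W,Y,X$ are traceless. For this choice, the product is associative if and only if $W=0$. No other choice gives an associative product.}
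\end{lem}
\begin{proof}
Contracting the first and third arguments of $R$ over $H$, we get
\[(d-2)\mu_2+(\tr\mu_2)\la\,,\ra+\cdots,\qquad (d-1)\mu_3+\cdots,\qquad d\mu_4+\cdots.\]
In each case the dots involve only $\mu|_H$ and the preceding $\mu_i$. Since $d\neq0,1,2$, the first and last assertions follow.

The Jacobi identity for the multiplication operators reads
\[\sum_{\text{cyclic in }a,b,c}\bigl(R(b,c,u,av)+R(b,c,v,au)\bigr)=0.\]
Suppose $W=0$, and take all five variables in $H$. The $o$-component of $av$ is $\la a,v\ra$, so the identity becomes
\[\sum_{\rm cyclic}\bigl(\la a,v\ra Y(b,c,u)+\la a,u\ra Y(b,c,v)\bigr)=0.\]
Contracting $a$ with $v$ gives $(d-1)Y=0$. Next take $c=o$ and the other variables in $H$. Then
\[\la a,v\ra X(b,u)+\la a,u\ra X(b,v)-\la b,v\ra X(a,u)-\la b,u\ra X(a,v)=0,\]
and the same contraction gives $dX=0$. Hence $R=0$.
\end{proof}

We always make this choice. Then $W$ is the traceless part of a curvature tensor which is quadratic in $\mu$. In a realization it takes values in $[2^2]$.

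\begin{defi}
A {\bf moment system} on $V$ is a sequence $M$ of symmetric $j$-linear forms $M_j$ of degree $-2$ such that $M_2=\la\,,\ra$ and $M_{j+1}(1,-)=M_j$. For a graph $\Gamma$, the scalar $M(\Gamma)$ is obtained by placing the forms $M_j$ at the vertices and contracting along the edges. Its degree is $2|\Gamma|$, where $|\Gamma|$ is the number of edges minus the number of vertices.
\end{defi}

The polarizations of $a\mapsto\la a(a(\cdots a)),1\ra$ form a moment system $M^\mu$.

For a commutative Frobenius algebra with trace $\int$, let $e$ be the product of the two factors of the Casimir element, and put $\chi_l=\int e^l$. The contraction of the forms $\int a_1\cdots a_j$ along a connected graph with first Betti number $l$ equals $\chi_l$. If $W=0$, this applies to $V$ with $\int a=\la a,1\ra$. Thus, for connected $\Gamma$,
\begin{equation}\label{tqft}
M^\mu(\Gamma)\equiv\chi_{|\Gamma|+1}
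\end{equation}
modulo the tensor ideal generated by $W$.

\subsection{Gaussian expansions}
Let $c$ be a non-degenerate critical point of a polynomial $f$ in $n$ variables, with Hessian determinant $\Delta_c$. We write $\la\phi\ra_c=\phi(c)+O(\hbar)$ for the formal Gaussian expansion at $c$ of
\[(2\pi\hbar)^{-n/2}\Delta_c^{1/2}\int\phi\,e^{-(f-f(c))/\hbar}.\]
It satisfies
\begin{equation}\label{parts}
\la\phi\,\partial_if\ra_c=\hbar\la\partial_i\phi\ra_c,\qquad
\Bigl(\hbar^2\partial_\hbar+\frac{n\hbar}2\Bigr)\la\phi\ra_c=\la(f-f(c))\phi\ra_c.
\end{equation}
By Wick's theorem, $\la1\ra_c=\sum_\Gamma f_c(\Gamma)\hbar^{|\Gamma|}$, where $\Gamma$ runs over graphs with all valences at least three. Here $f_c(\Gamma)$ is the contraction of the tensors $-\partial^jf(c)$ by the inverse Hessian, divided by the order of the automorphism group of $\Gamma$. The connected graphs give $\log\la1\ra_c$.

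For a Laurent series $G=\sum G_l\hbar^l$, we put $\hat G=\sum G_l\,t^{2l+1}/(2l+1)!!$. Double factorials of negative odd integers are defined by the usual recursion. Division of $G$ by $\hbar$ corresponds to the operator $\partial=t^{-1}d/dt$. We need the Bessel series
\[S_\nu=\sum_{l\geq0}\frac{(\frac12-\nu)_l(\frac12+\nu)_l}{l!}\Bigl(\frac\hbar2\Bigr)^l=1+b_\nu\hbar+\cdots,\qquad b_\nu=\frac18-\frac{\nu^2}2,\]
where $(a)_l$ is the rising factorial. With $t=2\sin(\varphi/2)$, the hypergeometric expansion of the sine gives
\begin{equation}\label{hat}
\hat S_\nu=\frac{\sin\nu\varphi}\nu,\qquad\partial=\frac1{\sin\varphi}\frac d{d\varphi}.
\end{equation}
Equivalently, $S_\nu$ is the normalized expansion of $\int e^{-(1-\cos\varphi)/\hbar}\cos\nu\varphi\,d\varphi$ at $\varphi=0$.

From now on, $f=f_n$ is one of the two polynomials in the introduction. It has $n$ variables and degree $r=6/n$. The {\bf weight} of a polynomial is its degree divided by $r$. We call a polynomial {\bf invariant} if it is even (for $n=1$), or if it is fixed by the exchange of $x$ and $y$ and by $(x,y)\mapsto(\zeta x,\zeta^{-1}y)$ with $\zeta^3=1$ (for $n=2$). We define invariant polynomials $v_\nu$ of weight $\nu-\frac16$ by
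\begin{align*}
n=1:&\quad v_{1/6}=1,\quad v_{1/2}=4x^2-1,\quad v_{5/6}=16x^4-12x^2+1,\\
n=2:&\quad v_{1/6}=1,\quad v_{5/6}=1-2xy.
\end{align*}
Put $\sigma_c=-f(c)$, and define $\delta_c$ by $\Delta_c=(-1)^{n-1}36\,\sigma_c\delta_c$. The critical points are as follows.
\[\begin{array}{c|ccc|cc}
&\multicolumn{3}{c|}{n=1}&\multicolumn{2}{c}{n=2}\\
c&\pm\sqrt3/2&\pm1/2&0&(0,0)&(\zeta,\zeta^{-1}),\ \zeta^3=1\\\hline
\sigma_c&1&-1&1&1&-1\\
\delta_c&4&4/3&1&1&3\\
v_{1/2}(c)&2&0&-1&&
\end{array}\]
On the critical set we have $\sigma v_\nu=v_{1-\nu}$. The $v_\nu$ are orthogonal for the pairing $(u,v)=\sum_cu(c)v(c)/\delta_c$, and $(v_\nu,v_\nu)=4-n$.

\begin{lem}\label{bessel}
{\it {\rm(1)} We have $\la v_\nu\ra_c=v_\nu(c)S_\nu(\sigma_c\hbar)$ at every critical point.

{\rm(2)} For an invariant polynomial $\phi$ of weight at most $w$, there are constants $\zeta_{\nu,l}$, independent of $c$, such that $\la\phi\ra_c=\sum\zeta_{\nu,l}\hbar^l\la v_\nu\ra_c$. The sum is over $l\geq0$ and $\nu$ with $l+\nu-\frac16\leq w$.}
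\end{lem}
\begin{proof}
(1) For $n=1$, put $x=\cos\theta$. Then $f=\cos6\theta$ and $v_\nu\,dx=-\sin(6\nu\theta)\,d\theta$. Near the critical point $\theta=\pi j/6$, put $\varphi=6\theta-\pi j$, so that $f-f(c)=\sigma_c(1-\cos\varphi)$. The even part of $\sin(6\nu\theta)$ in $\varphi$ is $\sin(\pi j\nu)\cos\nu\varphi$, and the claim follows.

For $n=2$, put $v=v_{5/6}$. We have
\[f=\tfrac13(xf_x+yf_y)-v,\qquad v^2=1-\tfrac23(y^2f_x+yf_y).\]
By \eqref{parts}, we get $\la f\ra_c=-\la v\ra_c+\frac23\hbar\la1\ra_c$ and $\la fv\ra_c=-\la1\ra_c+\frac43\hbar\la v\ra_c$. Therefore
\[(\hbar^2\partial_\hbar+\tfrac\hbar3-\sigma_c)\la1\ra_c=-\la v\ra_c,\qquad(\hbar^2\partial_\hbar-\tfrac\hbar3-\sigma_c)\la v\ra_c=-\la1\ra_c.\]
Eliminating $\la v\ra_c$ gives a recursion which determines $\la1\ra_c$ from its constant term. A comparison of coefficients shows that $S_{1/6}(\sigma_c\hbar)$ and $\sigma_cS_{5/6}(\sigma_c\hbar)$ solve the system.

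(2) The leading terms of the $\partial_if$ are multiples of $x^5$, or of $x^2$ and $y^2$. By division and averaging over the symmetries, we can write $\phi=\phi_0+\sum\phi_i\partial_if$. Here $\phi_0$ is a combination of those $v_\nu$ which have weight at most $w$, and $\sum\partial_i\phi_i$ is invariant of weight at most $w-1$. Now use \eqref{parts} and induction.
\end{proof}

\section{Characteristic classes}

For a moment system $M$ and a critical point $c$ of $f_n$, we put
\[Z_c(M)=\sum_\Gamma f_c(\Gamma)M(\Gamma),\qquad T_n(M)=\Bigl[\sum_c(\sigma_c\delta_c)^{g-1}Z_c(M)\Bigr]_{2k}.\]
The bracket means the part of degree $2k$, which is a finite sum.

\subsection{Two relations}

\begin{lem}\label{vanish}
{\it Let $M$ be any moment system on the graded $K$-module $K\otimes V$, where $H$ is the symplectic vector space of dimension $2g$ placed in degree one. Then $T_1(M)=T_2(M)=0$.}
\end{lem}
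\begin{proof}
Write a point of $V^n$ as $s1+\xi+t\,o$. Here $s$ and $t$ are $n$-tuples of even coordinates, and $\xi$ consists of $2gn$ odd coordinates. Define a function $\mathcal L$ on $V^n$ by replacing each monomial of degree $j$ in $f$ with the corresponding value of $M_j$. A term of degree $a$ in $\xi$ and degree $b$ in $t$ has its coefficient in $K^{a+2b-2}$. The axioms of a moment system give
\[\mathcal L=t\cdot\nabla f(s)+\frac12\sum_{i,j}\partial_i\partial_jf(s)\la\xi_i,\xi_j\ra+\mathcal L_+,\]
where $\mathcal L_+$ has coefficients of positive degree. The Taylor coefficients of $\mathcal L$ at $(c,0,0)$ are $\partial^jf(c)\otimes M_j$. So, by Wick's theorem, $Z_c(M)$ is the Gaussian expectation of $\exp(\mathcal L_2-\mathcal L)$, where $\mathcal L_2$ is the quadratic part at this point.

The expectation in $\xi$ is the Berezin integral, suitably normalized, divided by $\Delta_c^g$. Put
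\[\int d\xi\,\exp\bigl(t\cdot\nabla f(s)-\mathcal L\bigr)=\sum_\alpha t^\alpha\phi_\alpha(s).\]
In each degree of $K$, this is a polynomial which does not depend on $c$. For the remaining variables, use the coordinates $y=f''(c)(s-c)$, and write $\partial_if=y_i+\rho_i(y)$ with $\rho_i=O(y^2)$. The expectation of $t^\alpha\phi$ is
\[\partial_y^\alpha\phi|_{y=0}=\alpha!\Res\frac{\phi\,dy}{\prod y_i^{\alpha_i+1}}.\]
Compare the expansion of $e^{-t\cdot\rho}$ with the binomial series of $(y_i+\rho_i)^{-\alpha_i-1}$. Since $dy=\Delta_c\,ds$, we obtain a sum of Grothendieck residues
\[\Delta_c^{g-1}Z_c(M)=\sum_\alpha\alpha!\Res_c\frac{\phi_\alpha(s)\,ds}{\prod_i(\partial_if)^{\alpha_i+1}}.\]

Consider a term of $\phi_\alpha$ with coefficient in $K^{2k}$ which is a product of $q$ terms of the exponent. Then $2k=2gn+2|\alpha|-2q$. Its degree in $s$ is at most
\[rq-2gn-|\alpha|=(r-1)|\alpha|+(r-2)gn-rk.\]
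We have $n(r-2)/r=2/3$ for both polynomials. So, by \eqref{range}, this degree is less than $(r-1)(|\alpha|+n)-n$. The leading forms of the $\partial_if$ have no common zero except the origin. Hence the sum of the residues over all $c$ vanishes by the Euler-Jacobi theorem \cite[Chapter 5]{GH}.
\end{proof}

\subsection{The cocycles}
Write $\log S_{1/6}=\sum_{l\geq1}\beta_l\hbar^l$. By Lemma \ref{bessel} and \eqref{tqft}, we have
\begin{equation}\label{same}
Z_c(M^\mu)\equiv\exp\sum_{l\geq1}\sigma_c^l\beta_l\chi_{l+1}\pmod W
\end{equation}
in $\mathsf G$, for every critical point of either polynomial. Put $\mathcal V_n=\sum_c\sigma_c^{g-1+k}\delta_c^{g-1}$. Since $g-1+k=h+2m$, we have
\[\mathcal V_1=1+2\cdot4^{g-1}+2\epsilon(4/3)^{g-1},\qquad\mathcal V_2=1+\epsilon3^g.\]
We define
\[T(M)=\mathcal V_2T_1(M)-\mathcal V_1T_2(M).\]
By \eqref{same}, the scalar $T(M^\mu)$ lies in the tensor ideal generated by $W$. So we can fix a linear combination $\Psi$ of graphs with four legs and $2k-2$ vertices such that
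\begin{equation}\label{psi}
T(M^\mu)=W\cdot\Psi
\end{equation}
in $\mathsf G$. The dot means the contraction of the four legs.

Now realize $\mathsf G$ over $K=C^*(\dd)$, taking for $\mu$ the projection $\dd\to\dd_1$. Then $d\mu=0$, and $W$ becomes an equivariant map $\Lambda^2\dd_1\to[2^2]$. By (F1), it factors through the bracket. Thus there is an equivariant $1$-cochain $\tau:\dd\to\dd_2\to[2^2]$ with $d\tau=W$. We put
\[\Omega_k=\tau\cdot\Psi\in C^{2k-1}(\dd)^{\Sp(H)}.\]
Then $d\Omega_k=W\cdot\Psi=T(M^\mu)$, which is zero by Lemma \ref{vanish}. We have proved the following.

\begin{thm}
{\it The cochain $\Omega_k$ is an $\Sp(H)$-invariant cocycle of degree $2k-1$.}
\end{thm}

\section{Closed surface bundles}

Let $E'\to B'$ be a $\Sigma_m$-bundle with a section over a closed oriented manifold of dimension $2m-2$. It will be chosen in Subsection 4.3. Let $E''\to B''$ be the product bundle $\Sigma_h\times\Sigma_h\to\Sigma_h$ with the diagonal section. Denote the Euler classes of the vertical tangent bundles along the sections by $\hbar'$ and $\hbar''$.

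Over $B_0=B'\times B''$, remove small disks around the two sections. The orientation-reversing isometries between the two boundary circles form a circle bundle $q:B\to B_0$, whose Euler class is $N=\hbar'+\hbar''$ up to sign. Gluing gives a $\Sigma_g$-bundle $E\to B$, and $\dim B=2k-1$. We shall prove that $\int_B\Omega_k(\eta)\neq0$.

\subsection{A formal connected sum}
Let $\mathsf P$ be the tensor category freely generated by two commutative Frobenius algebras $A'$ and $A''$, with traces of degree $-2$ and with algebra homomorphisms $p'$ and $p''$ to the unit object. We impose the conditions
\[\chi'_0=\chi''_0=0,\qquad\chi'_1=2-2m,\qquad\chi''_1=2-2h.\]
For either algebra, define $\pt$ by $\int\pt\cdot a=p(a)$, and put $\hbar=p(e)$. Then $\pt\cdot a=p(a)\pt$ and $p(\pt)=\hbar$. Hence a connected graph with first Betti number $l$ and with $j\geq1$ legs evaluated by $p$ has the value $\hbar^{l+j-1}$.

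So the scalars are generated by the $\hbar$ and the $\chi_l$. Before the four conditions are imposed, these generators are algebraically independent. To see this, take the algebras $\C^{L+1}$ for all large $L$, with $\int a=\sum a_i/\hbar_i$ and $p(a)=a_0$, for which $\hbar=\hbar_0$ and $\chi_l=\sum\hbar_i^{l-1}$. Thus the ring of scalars of $\mathsf P$ is the polynomial ring
\[\mathcal F=\mathcal F'\otimes\mathcal F'',\qquad\mathcal F'=\C[\hbar',\chi'_2,\chi'_3,\dots],\quad\mathcal F''=\C[\hbar'',\chi''_2,\chi''_3,\dots].\]

Let $H'\subset A'$ be the orthogonal complement of $1$ and $\pt'$, and put $\mu'(x,y,z)=\int'xyz$ on $H'$. Define $H''$ and $\mu''$ in the same way. Then $H=H'\oplus H''$ has dimension $-2g$. There is a unique vector $a_0$ in $H$ for which
\[\mu(x,y,z)=(\mu'+\mu'')(x,y,z)+\sum_{\rm cyclic}\la a_0,x\ra\la y,z\ra\]
is traceless. This form defines a functor $\mathsf G\to\mathsf P$. We identify $V$ with $A'\oplus H''$ by the isometry
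\[1\mapsto1,\qquad x\mapsto x+\la a_0,x\ra1,\qquad o\mapsto\pt'-a_0-\tfrac12\bigl(\hbar'+\la a_0,a_0\ra\bigr)1.\]
For $a_i$ in $A'$ and $\xi_i$ in $H''$, we put
\[M^\sharp_j(a_1+\xi_1,\dots,a_j+\xi_j)=\int'\prod_ia_i+\int''\prod_i\bigl(p'(a_i)+\xi_i\bigr).\]
This is a second moment system on $V$, and $M^\sharp_3|_H=\mu$.

\begin{lem}\label{modN}
{\it Modulo $N=\hbar'+\hbar''$, we have $W\equiv0$, $M^\mu\equiv M^\sharp$ and $\chi_2\equiv\chi_2'+\chi_2''$.}
\end{lem}
\begin{proof}
Let $\tilde A$ be the algebra of pairs $(a',a'')$ with $p'(a')=p''(a'')$, with the trace $\int'+\int''$. It is the direct sum of the line spanned by $(\pt',N-\pt'')$ and the image of $V$ under $a+\xi\mapsto(a,p'(a)+\xi)$. Modulo $N$, this line is an ideal on which the trace vanishes. So $V$ becomes a commutative Frobenius algebra whose moments are $M^\sharp$. The first two claims follow from Lemma \ref{frob}.

The Casimir element of the span of $1$ and $\pt''$ multiplies to $2\pt''-\hbar''$. So the element $e$ of $V$ is represented by $(e',e''-2\pt''+N)$. Finally, $\int''(e''-2\pt'')^2=\chi''_2-4\hbar''+4\hbar''=\chi''_2$.
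\end{proof}

The two bundles give a realization of $\mathsf P$. Let $\mathcal O'$ be the local system on $B'$ of regular functions on the symplectic group of the fiber, and put $K'=H^*(B';\mathcal O')$. Cohomology with coefficients in a symplectic representation is the invariant part of the tensor product of $K'$ with that representation.

The section gives a class $u'\in H^1(E';H_1(\Sigma_m))$ which is the identity on fibers and vanishes along the section. By the Leray-Hirsch theorem, $A'=H^*(E';\mathcal O')$ is free over $K'$, on $1$, the components of $u'$, and the class $\pt'$ of the section. It is a Frobenius algebra for the fiber integral, and $p'$ is the restriction to the section. The Casimir element is the class of the diagonal, so $e'$ is the vertical Euler class. Hence $\chi'_{l+1}$ is the $l$-th Morita-Miller-Mumford class, and $\mu'$ is the fiber integral of $(u')^3$.

We do the same for $E''$ and work over $K=K'\otimes K''$. In particular, we obtain a homomorphism $\mathcal F\to H^*(B_0)$.

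\subsection{A division formula}

\begin{prop}\label{division}
{\it We have $T(M^\sharp)=N\mathcal R$ for a unique $\mathcal R\in\mathcal F$, and}
\[\int_B\Omega_k(\eta)=\pm\int_{B_0}\mathcal R.\]
\end{prop}
\begin{proof}
By Lemma \ref{modN}, we can write $W=ND$ in $\mathsf P$. The realization of $D$ is a flat section over $B_0$. By \eqref{psi}, we have $T(M^\mu)=N\,D\cdot\Psi$.

We first show that $\int_B\Omega_k(\eta)=\pm\int_{B_0}D\cdot\Psi$. Collapse the gluing circles in $E$. The classes $u'$ and $u''$ vanish along the sections, so they define a class $u$ on $E$ as in (F2), with $\pi_!(u^3)=q^*(\mu'+\mu'')$. Thus $[\eta_1]=q^*[\mu]$. A gauge transformation by the exponential of a section of $\dd_1$ does not change the class of $\Omega_k(\eta)$. So we may assume that $\eta_1=q^*\mu$ for a closed form $\mu$ on $B_0$. Then
\[\Omega_k(\eta)=\tau(\eta)\cdot q^*\Psi,\qquad d\tau(\eta)=q^*W.\]
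The fiber integral $D'=q_!\tau(\eta)$ is a flat section, and $\int_B\Omega_k(\eta)=\pm\int_{B_0}D'\cdot\Psi$. The Gysin sequence gives $[W]=\pm ND'$, and hence $ND=\pm ND'$ in cohomology. On each slice $\{b\}\times B''$, the local system is trivial and $N$ has degree $2-2h\neq0$. Therefore $D'=\pm D$.

It remains to replace $M^\mu$ with $M^\sharp$. By Lemma \ref{modN}, we can write $M^\sharp=M^\mu+NM^{(1)}$. We choose $M^{(1)}_j$ symmetric on $H\oplus\C o$ and zero for $j\leq2$, and we extend it by the rule $M^{(1)}_{j+1}(1,-)=M^{(1)}_j$. Then $M^\mu+\lambda M^{(1)}$ is a moment system, where $\lambda$ is a variable of degree two. Write
\[T(M^\mu+\lambda M^{(1)})=T(M^\mu)+\lambda\,T^{(1)}(\lambda)\quad\text{in }\mathcal F[\lambda].\]
By Lemma \ref{vanish} over $K[\lambda]$, the realization of $T^{(1)}(\lambda)$ is zero. So $\mathcal R=D\cdot\Psi+T^{(1)}(N)$ has the required properties. It is unique because $\mathcal F$ is a domain.
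\end{proof}

The realization on $B''$ maps $\mathcal F''$ onto $\C[\hbar'']/(\hbar''^2)$ and kills $\chi''_l$ for $l\geq2$. We apply this specialization from now on, keep $\mathcal F'$ formal, and write $\hbar=\hbar'$. Put
\[\Theta=\exp\sum_{l\geq1}\beta_l(\chi'_{l+1}-\hbar^l).\]
Let $\Theta_c$ be the same series with $\sigma_c^l\beta_l$ in place of $\beta_l$.

\begin{lem}\label{insert}
{\it For each $n$, there are invariant polynomials $U_i$ {\rm(}$i=0,1${\rm)} of weight at most $\frac23h-i$ such that, at every critical point,}
\begin{gather}
(\sigma_c\delta_c)^hZ_c(M^\sharp)=\Theta_c\,\la U_0+\hbar''U_1\ra_c,\label{ins1}\\
\la U_0\ra_c-\hbar\la U_1\ra_c=(\sigma_c\delta_c)^h(1+\sigma_cb_{1/6}\hbar)+O(\hbar^2).\label{ins2}
\end{gather}
\end{lem}
\begin{proof}
The function $\mathcal L$ for $M^\sharp$ is $\int'f(a)+\int''f(p'(a)+\xi)$. We first contract the edges of type $H''$. In the realization on $B''$, this is a Berezin integral over $2hn$ odd variables. It gives the Taylor series at $s=c$ of $(\sigma_c\delta_c)^{-h}U(s)$, evaluated at $s=p'(a)$, where
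\[U(s)=\bigl((-1)^{n-1}36\bigr)^{-h}\int d\xi\,\exp\Bigl(-\int''f(s+\xi)\Bigr)=U_0(s)+\hbar''U_1(s).\]
This polynomial is invariant, because the symmetries of $f$ are linear with determinant $\pm1$. A term of $U_i$ is a product of $hn-i$ terms of the exponent. So its degree is at most $r(hn-i)-2hn=r(\frac23h-i)$.

Next we contract the edges of type $A'$. The components without legs give $\exp\sum\sigma_c^l\beta_l\chi'_{l+1}$. A component with legs evaluated by $p'$ has the same power of $\hbar$ as in the ordinary Gaussian expansion. So these components give $\la U\ra_c/\la1\ra_c$, and \eqref{ins1} follows.

By Lemma \ref{modN} and \eqref{same}, the part of $Z_c(M^\sharp)$ in degrees $0$ and $2$ is $1+\sigma_cb_{1/6}\chi_2'$ modulo $N$. The corresponding part of $\Theta_c$ is $1+\sigma_cb_{1/6}(\chi_2'-\hbar)$. Substituting $\hbar''=-\hbar$ in these degrees of \eqref{ins1}, we get \eqref{ins2}.
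\end{proof}

\subsection{The choice of a bundle}
Let $\overline{\mathbb M}_{m,j}$ be the moduli space of stable curves of genus $m$ with $j$ marked points. We use the following Hodge integrals \cite{GP,BS}. If $a\geq0$, $l_i\geq1$ and $a+\sum l_i=m-1$, then
\begin{equation}\label{hodge}
\int_{\overline{\mathbb M}_{m,j+1}}\lambda_m\lambda_{m-1}\,\psi_0^a\prod_{i=1}^j\psi_i^{l_i+1}
=C_m\frac{(2m-2+j)!}{(2a-1)!!\prod_i(2l_i+1)!!},
\end{equation}
where $C_m\neq0$ depends only on $m$. The case $a=0$ follows from the case $a\geq1$ by the string equation.

The class $\lambda_m\lambda_{m-1}$ vanishes on the normalization of the boundary of $\overline{\mathbb M}_{m,1}$ \cite{Fa}. The classes which restrict to zero on the open moduli space are pushed forward from this normalization \cite[8.2.8]{De}. So the integral against $\lambda_m\lambda_{m-1}$ is given by a rational homology class of degree $2m-2$ of the pointed mapping class group. By Thom's theorem, we can choose $E'\to B'$ which represents a non-zero multiple of this class.

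\begin{lem}\label{socle}
{\it There is a linear functional $\mathcal I$ on $\mathcal F'[\hbar^{-1}]$, supported in degree $2m-2$, whose restriction to $\mathcal F'$ is a non-zero multiple of $\int_{B'}$, and which satisfies
\[\mathcal I(\Theta G)=\Res_{t=0}\frac{d\hat G}{\hat S_{1/6}^{\,2m-1}}\]
for every Laurent series $G$ in $\hbar$.}
\end{lem}
\begin{proof}
The elements $\psi=-\hbar$ and $\kappa_l=(-1)^l(\hbar^l-\chi'_{l+1})$ generate $\mathcal F'$ freely. They are realized by the classes of the same names on $\overline{\mathbb M}_{m,1}$. The push-forwards of $\prod\psi_i^{l_i+1}$ are universal polynomials $\kappa(l_1,\dots,l_j)$, which form a basis of $\C[\kappa_1,\kappa_2,\dots]$. If $S_{1/6}=\sum s_l\hbar^l$, then we have \cite{KMZ}
\[\exp\Bigl(-\sum_l\beta_l\kappa_l\Bigr)=\sum_j\frac{(-1)^j}{j!}\sum_{l_i\geq1}s_{l_1}\cdots s_{l_j}\,\kappa(l_1,\dots,l_j).\]
For every integer $a$, define $\mathcal I(\psi^a\kappa(l_1,\dots,l_j))$ in degree $2m-2$ to be the right side of \eqref{hodge} divided by $(-1)^{m-1}(2m-2)!\,C_m$. The sign cancels the change from $\hbar$ and $(-1)^l\kappa_l$ to $\psi$ and $\kappa_l$. Thus $(2a-1)!!\,\mathcal I(\Theta\hbar^a)$ is the coefficient of $t^{2(m-1-a)}$ in
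\[\sum_j\binom{2m-2+j}j\bigl(1-\hat S_{1/6}/t\bigr)^j=\bigl(\hat S_{1/6}/t\bigr)^{1-2m}.\]
This is the claim for $G=\hbar^a$.
\end{proof}

Write $\mathcal R=\mathcal R_0+\hbar''\mathcal R_1$ and $T(M^\sharp)=\mathcal T_0+\hbar''\mathcal T_1$. Then $\mathcal R_1=-\hbar^{-2}(\mathcal T_0-\hbar\mathcal T_1)$, and $\int_{B_0}\mathcal R=(2-2h)\int_{B'}\mathcal R_1$. By Proposition \ref{division} and \eqref{ins1}, the number $\int_B\Omega_k(\eta)$ is a non-zero multiple of $\mathcal V_2\Lambda_1-\mathcal V_1\Lambda_2$, where
\begin{equation}\label{Lambda}
\Lambda_n=\sum_c(\sigma_c\delta_c)^{m-1}\,\mathcal I\Bigl(\hbar^{-2}\Theta_c\bigl(\la U_0\ra_c-\hbar\la U_1\ra_c\bigr)\Bigr).
\end{equation}

\subsection{Non-vanishing}
We put
\begin{gather*}
G_\nu=\hbar^{-2}S_\nu+(b_{1/6}-b_\nu)\hbar^{-1}S_{1-\nu},\qquad\rho_\nu=\mathcal I(\Theta G_\nu),\\
w_\nu=\frac{(\sigma^h\delta^h,v_\nu)(\delta^m,v_\nu)}{(v_\nu,v_\nu)}.
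\end{gather*}
The numbers $w_\nu$ depend on $n$, but the numbers $\rho_\nu$ do not. For $n=2$ we set $w_{1/2}=0$.

\begin{lem}\label{weights}
{\it We have $\mathcal V_n=\sum_\nu w_\nu$ and $\Lambda_n=\sum_\nu\rho_\nu w_\nu$.}
\end{lem}
\begin{proof}
The first formula is the expansion of $\mathcal V_n=(\sigma^h\delta^h,\delta^m)$ in an orthogonal basis. For the second, Lemma \ref{bessel} gives
\[\la U_0\ra_c-\hbar\la U_1\ra_c=\sum\zeta_{\nu,l}\,\hbar^l\,v_\nu(c)S_\nu(\sigma_c\hbar),\qquad l+\nu-\tfrac16\leq\tfrac23h.\]

The terms with $l\geq2$ do not contribute to \eqref{Lambda}. Indeed, by \eqref{hat}, the odd series $\partial^{2-l}\hat S_\nu$ is a combination of the functions $\sin(\nu+i)\varphi$ with $|i|\leq l-2$. So it is a polynomial in $\hat S_{1/6}=6\sin(\varphi/6)$ of degree at most
\[6(\nu+l-2)\leq4h-11<2m-1.\]
The residue in Lemma \ref{socle} is therefore zero.

The terms with $l\leq1$ are determined by \eqref{ins2}. On the critical set, we have
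\[\sum_\nu\zeta_{\nu,0}v_\nu=\sigma^h\delta^h,\qquad\sum_\nu\zeta_{\nu,1}v_\nu=\sum_\nu\zeta_{\nu,0}(b_{1/6}-b_\nu)v_{1-\nu}.\]
So these terms add up to $\hbar^2\sum_\nu\zeta_{\nu,0}v_\nu(c)G_\nu(\sigma_c\hbar)$. By homogeneity, $\mathcal I(\Theta_cG_\nu(\sigma_c\hbar))=\sigma_c^{m-1}\rho_\nu$. Hence $\Lambda_n=\sum_\nu\rho_\nu\zeta_{\nu,0}(\delta^m,v_\nu)$, as claimed.
\end{proof}

\begin{lem}\label{rho}
{\it Put $P_1=6(m+1)4^m$ and $P_2=\frac23(m+5)(4/3)^m$. There is a constant $C\neq0$ such that}
\[\rho_{1/6}=C(P_2+3P_1),\qquad\rho_{1/2}=-2CP_2,\qquad\rho_{5/6}=C(P_2-3P_1).\]
\end{lem}
\begin{proof}
Put $\theta=\varphi/6$ and $\Pi(\theta)=\cos\theta/\sin^{2m}\theta$. By Lemma \ref{socle} and integration by parts, $\rho_\nu$ is $(2m-1)6^{-2m}$ times the residue of $\Pi\,\hat G_\nu\,d\varphi$ at $\varphi=0$. By \eqref{hat},
\[\hat G_\nu=\frac1{\sin\varphi}\frac d{d\varphi}\Bigl(\frac{\cos\nu\varphi}{\sin\varphi}\Bigr)+\frac12\Bigl(\nu^2-\frac1{36}\Bigr)\frac{\cos(1-\nu)\varphi}{\sin\varphi}.\]
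The form $\Pi\,\hat G_\nu\,d\varphi$ has period $6\pi$ and decays as $\operatorname{Im}\varphi\to\pm\infty$. So its residues at $\varphi=\pi j$, $0\leq j\leq5$, add up to zero.

Let $1\leq j\leq5$. The two terms of $\hat G_\nu$ contribute the residues
\[-\tfrac12\cos(\pi j\nu)\bigl(\tfrac1{36}\Pi''+\nu^2\Pi\bigr)\quad\text{and}\quad\tfrac12\cos(\pi j\nu)\bigl(\nu^2-\tfrac1{36}\bigr)\Pi,\]
evaluated at $\theta=\pi j/6$. Their sum is $-\frac1{72}\cos(\pi j\nu)(\Pi''+\Pi)$, and
\[\Pi''+\Pi=\frac{2m\cos\theta}{\sin^{2m}\theta}\Bigl(\frac{2m+1}{\sin^2\theta}-2m+2\Bigr).\]
This equals $2mP_1\cos\theta$ for $j=1,5$, equals $2mP_2\cos\theta$ for $j=2,4$, and vanishes for $j=3$. For $\nu=\frac16,\frac12,\frac56$, the product $\cos(\pi j\nu)\cos(\pi j/6)$ is $\frac34,0,-\frac34$ when $j=1,5$. It is $\frac14,-\frac12,\frac14$ when $j=2,4$. The lemma follows.
\end{proof}

By the two lemmas,
\[\Lambda_n/C=P_2\mathcal V_n+3P_1(w_{1/6}-w_{5/6})-3P_2w_{1/2}.\]
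We put
\[\mathsf a_j=\tfrac124^j+1,\qquad\mathsf b_j=\tfrac32(4/3)^j,\qquad\mathsf c_j=4^j-1,\qquad\mathsf d_j=\frac{9^j-4^j}{3^j(4^j-1)}.\]
For $n=1$, the table in Subsection 2.3 shows that the pairings of $\delta^j$ with $v_{1/6},v_{1/2},v_{5/6}$ are $\mathsf a_j+\mathsf b_j$, $\mathsf c_j$, $\mathsf a_j-\mathsf b_j$. For $n=2$, its pairings with $v_{1/6},v_{5/6}$ are $1+3^j$ and $1-3^j$. Using $\sigma v_\nu=v_{1-\nu}$, we obtain
\begin{align*}
n=1:&\quad3(w_{1/6}-w_{5/6})=2(\mathsf a_h\mathsf b_m+\epsilon\,\mathsf b_h\mathsf a_m),\qquad3w_{1/2}=\mathsf c_h\mathsf c_m,\\
n=2:&\quad w_{1/6}-w_{5/6}=3^m+\epsilon3^h.
\end{align*}
Multiplying out with $g=h+m$, we find
\begin{multline*}
2\mathcal V_2(\mathsf a_h\mathsf b_m+\epsilon\,\mathsf b_h\mathsf a_m)-3\mathcal V_1(3^m+\epsilon3^h)\\
=3^{1-m}(4^h-1)(9^m-4^m)+\epsilon\,3^{1-h}(4^m-1)(9^h-4^h)=3\mathsf c_h\mathsf c_m(\mathsf d_m+\epsilon\,\mathsf d_h).
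\end{multline*}
Therefore $\mathcal V_2\Lambda_1-\mathcal V_1\Lambda_2=\frac23\,C\,4^m\mathsf c_h\mathsf c_m\,Q$, where
\begin{equation}\label{Q}
Q=27(m+1)(\mathsf d_m+\epsilon\,\mathsf d_h)-(m+5)(3^{-m}+\epsilon3^h).
\end{equation}

\begin{lem}\label{nonzero}
{\it We have $Q\neq0$ for all $h,m\geq2$.}
\end{lem}
\begin{proof}
For $j\geq2$ we have $\frac45(3/4)^j<\mathsf d_j<\frac12$. If $h\geq4$, the first term of \eqref{Q} has absolute value less than $27(m+1)$, and the second has absolute value greater than $80(m+5)$. If $h=3$, then $\epsilon=-1$, and the corresponding bounds are $14(m+1)$ and $26(m+5)$.

If $h=2$, then $\mathsf d_h=13/27$, and
\[Q=27(m+1)\mathsf d_m+4m-32-(m+5)3^{-m}>21(m+1)(3/4)^m+4m-33.\]
The right side is positive for $m\geq9$. It is also positive for $2\leq m\leq8$, because $(m+1)(3/4)^m$ equals $27/16$ for $m=2,3$ and exceeds $9/10$ for $4\leq m\leq8$.
\end{proof}

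Hence $\int_B\Omega_k(\eta)\neq0$, and we arrive at our main result.

\begin{thm}\label{main}
{\it Let $g\geq4$ and $\frac23(g-1)<k\leq g-1$. Then the characteristic map
\[\Phi:H^{2k-1}\bigl(\ODer^+(\hat LH/(\omega))\bigr)^{\Sp(H)}\to H^{2k-1}(\mathcal M_g;\R)\]
is non-zero. In particular, $H^{2k-1}(\mathcal M_g;\Q)\neq0$, and the image of $\Phi$ is strictly larger than the algebra generated by the Morita-Miller-Mumford classes.}
\end{thm}

\begin{cor}
{\it For $g\geq2$, the image of $\Phi$ contains a non-zero class of odd degree if and only if $g\geq4$. The map $\Phi$ is surjective for $g=4$. For $g=5$, it is surjective in every degree except possibly $14$.}
\end{cor}
\begin{proof}
The odd rational cohomology vanishes for $g=2$ \cite{Ig} and $g=3$ \cite{Lo}. Modulo the polynomials in the Morita-Miller-Mumford classes, the cohomology of $\mathcal M_4$ is one line in degree $5$ \cite{To}. That of $\mathcal M_5$ consists of one line in each of the degrees $5$, $7$ and $14$ \cite{BW}. Now apply Theorem \ref{main} and \cite[Section 4]{MT}.
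\end{proof}

\begin{rem}
The pair $(h,m)=(2,1)$ corresponds to $g=3$ and $k=2$, which also satisfy \eqref{range}. For this pair, \eqref{Q} gives $Q=56-56=0$, in agreement with $H^3(\mathcal M_3;\Q)=0$.
\end{rem}

\begin{rem}
We do not determine the lowest degree of an odd class. The odd rational cohomology vanishes in degrees at most $(2g-2)/3$ by \cite{Bo,MW}, so our classes begin at about twice this bound. We do not know what happens in between for general $g$. We also do not know whether Looijenga's class in $H^6(\mathcal M_3)$ \cite{Lo} lies in the image of $\Phi$.
\end{rem}

\end{document}
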